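\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}

\title{A Sarkisov theorem for del Pezzo fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\to B$ be a fibration whose generic fibre is a del Pezzo surface of degree $k\leqslant 3$ and Picard rank $1$. We prove that it is birationally rigid if $k(k+3)K_{B}+\phi^{*}\Lambda$ is pseudoeffective, where $\phi$ is the moduli map and $\Lambda$ is the CM line bundle. The singularities of $X$ and the dimension of $B$ are arbitrary. For cubic surfaces this gives a criterion in terms of $72K_{B}+\Delta$, where $\Delta$ is the discriminant, and the number $72$ is optimal.
\end{abstract}

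\maketitle

\section{Introduction.}
\label{section:introduction}

Conic bundles and del Pezzo fibrations are the Mori fibre spaces\footnote{Varieties are projective and defined over $\mathbb{C}$, unless another field is indicated.} of relative dimension one and two. For conic bundles, there is a rigidity criterion that works over any base. It was found in \cite{Sa82}.

\begin{theorem}
\label{theorem:Sarkisov}
Let $X\to B$ be a standard conic bundle with discriminant $\Delta$. If $|4K_{B}+\Delta|\ne\emptyset$, then every birational map from $X$ to a conic bundle takes fibres to fibres.
\end{theorem}

Every conic bundle has a standard model. For threefold conic bundles, the rationality problem has recently been settled in \cite{CKPZ26}.

By a \emph{del Pezzo fibration of degree $k$} we mean a surjective morphism $\psi\colon X\to B$ with $\dim B\geqslant 1$ whose generic fibre $S$ is a smooth del Pezzo surface over $\mathbb{C}(B)$ such that $K_{S}^{2}=k$ and $\mathrm{rk}\,\mathrm{Pic}(S)=1$. Throughout the paper $k\leqslant 3$.

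We call $\psi$ \emph{rigid} if for every Mori fibre space $Y\to T$, every birational map $X\dashrightarrow Y$ identifies the subfields $\mathbb{C}(B)$ and $\mathbb{C}(T)$. The two generic fibres are then isomorphic by Theorem~\ref{theorem:surfaces}, so this property implies birational rigidity in the usual sense. In particular, it implies that $X$ is nonrational and is not birational to a conic bundle. The basic result on rigidity was obtained in \cite{Pu98}.

\begin{theorem}
\label{theorem:Pukhlikov}
Suppose that $B=\mathbb{P}^{1}$, that $X$ is smooth with $\mathrm{rk}\,\mathrm{Pic}(X)=2$, and that $X$ is general if $k=3$. If $K_{X}^{2}\not\in\mathrm{Int}\,\overline{\mathrm{NE}}(X)$, then $\psi$ is rigid.
\end{theorem}

This is weaker than Theorem~\ref{theorem:Sarkisov} in three respects. First, a del Pezzo fibration need not have a smooth model with $\mathrm{rk}\,\mathrm{Pic}(X)=2$ (see \cite{Co96}, \cite{AFK22}). The known extensions of Theorem~\ref{theorem:Pukhlikov} allow only certain quotient singularities (see \cite{Kr18}, \cite{AK17}, \cite{Ok18}).

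Second, infinitely many families of smooth fibrations of degree $3$ violate the condition on $K_{X}^{2}$ (see \cite{BCZ04}). Their very general members are nonrational by \cite{Ch08}, with one exception. That proof goes by degeneration, so it gives neither rigidity nor information about a given member.

Third, the base is a curve. Over bases of higher dimension, rigidity is proved in \cite{Pu15} for certain fibres of large dimension. For del Pezzo fibrations over projective spaces, stable nonrationality of very general members is studied in \cite{KO20}.

We give a criterion that has none of these restrictions. Let $\mathfrak{M}_{k}$ be the K-moduli compactification of the moduli space of smooth del Pezzo surfaces of degree $k$ (see \cite{OSS16}). Let $\Lambda$ be its CM line bundle, which is an ample $\mathbb{Q}$-line bundle normalized as in \eqref{equation:CM}. The surface $S$ defines a map $\phi\colon B\dashrightarrow\mathfrak{M}_{k}$. After blowing up $B$, we can always assume that $B$ is smooth and $\phi$ is a morphism. Our main result is proved in Section~\ref{section:main}.

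\begin{theorem}
\label{theorem:main}
Suppose that $B$ is smooth, that $\phi$ is a morphism, and that
$$
k\big(k+3\big)K_{B}+\phi^{*}\Lambda
$$
is pseudoeffective. Then $\psi$ is rigid. In particular, $X$ is nonrational.
\end{theorem}

For cubic surfaces, the criterion can be put in the form of Theorem~\ref{theorem:Sarkisov}.

\begin{corollary}
\label{corollary:cubic}
Suppose that $k=3$, that $B$ is smooth, and that $X$ is a relative cubic in a $\mathbb{P}^{3}$-bundle over $B$. Let $\Delta\subset B$ be a reduced divisor such that the fibre over a general point of each of its components is a singular cubic surface having only nodes. If $\mathrm{mult}_{P}(\Delta)\leqslant 72$ for all $P\in B$, and $72K_{B}+\Delta$ is pseudoeffective, then $\psi$ is rigid.
\end{corollary}

For instance, a fibration of degree $3$ over $\mathbb{P}^{1}$ with $144$ nodal fibres is rigid, whatever its other fibres are. Over $\mathbb{P}^{1}$ we can also use the degenerations that the moduli map does not see.

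\begin{theorem}
\label{theorem:line}
Suppose that $B=\mathbb{P}^{1}$ and that $\psi$ is not rigid.
\begin{enumerate}
\item There is a threefold $X'\to\mathbb{P}^{1}$ with canonical singularities and generic fibre $S$ such that $-K_{X'}$ is relatively ample and $K_{X'}^{3}<2k^{2}$.
\item If $\psi$ is a Mori fibre space, and $X$ is smooth along every fibre that is not a K-semistable del Pezzo surface, then $K_{X}^{3}<2k^{2}$.
\end{enumerate}
\end{theorem}

This applies to all members of the families considered in \cite{BCZ04} and \cite{Ch08}.

\begin{corollary}
\label{corollary:scroll}
Let $X$ be any smooth divisor with $\mathrm{rk}\,\mathrm{Pic}(X)=2$ in the linear system $|3M+nL|$ on $\mathrm{Proj}(\oplus_{i=1}^{4}\mathcal{O}_{\mathbb{P}^{1}}(d_{i}))$. Here $M$ is the tautological class, $L$ is a fibre, and $d_{1}\geqslant\cdots\geqslant d_{4}=0$. If
$$
3\big(d_{1}+d_{2}+d_{3}\big)+4n\geqslant 18,
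$$
then $X\to\mathbb{P}^{1}$ is rigid. This inequality fails for only finitely many families.
\end{corollary}

These results are not a complete rationality criterion: we do not decide which fibrations below the bounds are rational.

As in \cite{Pu98}, we study the self-intersection of a mobile linear system. However, we make no attempt to exclude its maximal singularities in the fibres. We pass to a model on which there are none, and we bound $K^{3}$ on that model by a semipositivity theorem. Our use of semipositivity and of basis type divisors is inspired by \cite{CP21} and \cite{BX19}.

The loss in this argument is as small as it can be, as the next example shows.

\begin{proposition}
\label{proposition:sharp}
For every $c<72$, Corollary~\ref{corollary:cubic} becomes false if $72K_{B}+\Delta$ is replaced by $cK_{B}+\Delta$.
\end{proposition}

\begin{proof}
Put $B=\mathbb{P}^{r}$ with $r\geqslant 14$, and
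$$
V=\mathrm{Proj}\Big(\mathcal{O}_{B}(3r)\oplus\mathcal{O}_{B}(3r)\oplus\mathcal{O}_{B}(r)\oplus\mathcal{O}_{B}\Big).
$$
Let $M$ be the tautological class, and let $L$ denote a hyperplane in $B$ and also its pull back. Let $X\in|3M-3rL|$ be given by
$$
x_{1}x_{4}^{2}+x_{3}^{3}+\sum\alpha_{I}x^{I}=0,
$$
where $x^{I}$ runs through the $14$ cubic monomials other than
\begin{equation}
\label{equation:monomials}
x_{1}x_{4}^{2},\ \ x_{2}x_{4}^{2},\ \ x_{3}^{3},\ \ x_{3}^{2}x_{4},\ \ x_{3}x_{4}^{2},\ \ x_{4}^{3},
\end{equation}
and the $\alpha_{I}$ are general forms of the appropriate degrees, which are positive.

Let $\Sigma\cong\mathbb{A}^{14}$ be the space of cubic forms of this shape. Take $\Phi\in\Sigma$, and write $\Phi_{i}=\partial\Phi/\partial x_{i}$. Modulo the monomials $x^{I}$, the forms
$$
x_{1}\Phi_{1},\ \ x_{2}\Phi_{1},\ \ x_{3}\Phi_{3},\ \ x_{4}\Phi_{3},\ \ x_{3}\Phi_{1},\ \ x_{4}\Phi_{1}
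$$
are obtained from \eqref{equation:monomials} by an invertible triangular matrix. Hence the map from $\mathrm{GL}_{4}\times\Sigma$ to the space of all cubic forms is smooth. The discriminant of a cubic form is irreducible of degree $32$. So its restriction to $\Sigma$ is reduced and has multiplicity at most $32$ at every point.

Stratify $\Sigma$ by smooth strata on which this multiplicity is constant, in such a way that $\Phi_{0}=x_{1}x_{4}^{2}+x_{3}^{3}+x_{1}^{2}x_{2}$ is a stratum. The map $(\alpha_{I})\colon\mathbb{C}^{r+1}\setminus 0\to\Sigma$ is surjective, and it is transversal to all strata by generic smoothness. Therefore the discriminant $\Delta$ of $X\to B$ is reduced, its multiplicities are at most $32$, and its general points correspond to cubics with one node.

The surface $\Phi_{0}=0$ has a point of type $\mathbb{E}_{6}$, so the local monodromy near it is the whole Weyl group of $\mathbb{E}_{6}$. This gives $\mathrm{rk}\,\mathrm{Pic}(S)=1$. We have
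$$
\deg\Delta=24\cdot 7r-32\cdot 3r=72r,
$$
and thus $cK_{B}+\Delta$ is ample for $r\gg 0$.

Let $G\subset X$ be a general member of the pencil generated by $x_{1}$ and $x_{2}$. By adjunction, $K_{G}\sim -L|_{G}$. So the canonical class of a resolution of $G$ is not pseudoeffective. Resolve the map $(x_{1}:x_{2})\colon X\dashrightarrow\mathbb{P}^{1}$, and run the minimal model program over $\mathbb{P}^{1}$ (see \cite{BCHM10}). It ends with a Mori fibre space $Y\to T$ such that $x_{1}/x_{2}\in\mathbb{C}(T)$. Since $x_{1}/x_{2}\not\in\mathbb{C}(B)$, the fibration $X\to B$ is not rigid.
\end{proof}

\section{Preliminaries.}
\label{section:preliminaries}

We use the language of \cite{KM98}, and we write $a(E,Z)$ for the discrepancy of a divisor $E$ over $Z$. We need the classical theorem of Segre, Manin and Iskovskikh (see \cite{Is96}).

\begin{theorem}
\label{theorem:surfaces}
Let $S$ be a smooth del Pezzo surface over a field of characteristic $0$, with $K_{S}^{2}\leqslant 3$ and $\mathrm{rk}\,\mathrm{Pic}(S)=1$. Then $S$ is not birational to a conic bundle. Every smooth del Pezzo surface of Picard rank $1$ that is birational to $S$ is isomorphic to $S$.
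\end{theorem}

A canonical mobile boundary on a del Pezzo surface stays log canonical when its coefficient is increased by a definite amount.

\begin{lemma}
\label{lemma:lct}
Let $F$ be a smooth del Pezzo surface of degree $k$, and let $\mathcal{M}$ be a linear system on $F$ without fixed components. Suppose that $t\mathcal{M}\equiv -K_{F}$, and that $t\,\mathrm{mult}_{P}(\mathcal{M})\leqslant 1$ for all $P\in F$. Then the log canonical threshold of the base ideal of $\mathcal{M}$ is at least $(1+1/k)t$.
\end{lemma}

\begin{proof}
Let $P$ be a base point. For a log canonical ideal on a smooth surface, every divisor computing the minimal log discrepancy at a point is obtained by a weighted blow up (see \cite{Ka17}). So the threshold at $P$ equals $(p+q)/v(\mathcal{M})$, where $v$ is a monomial valuation with weights $p\geqslant q$ in suitable local coordinates.

Put $\alpha=tv(\mathcal{M})/p$. Then $\alpha\leqslant t\,\mathrm{mult}_{P}(\mathcal{M})\leqslant 1$. For general $M_{1},M_{2}\in\mathcal{M}$, we have
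$$
k\geqslant t^{2}\big(M_{1}\cdot M_{2}\big)_{P}\geqslant\frac{t^{2}v(\mathcal{M})^{2}}{pq}=\frac{\alpha^{2}p}{q}.
$$
Consequently,
$$
\frac{p+q}{tv(\mathcal{M})}=\frac{1}{\alpha}\Big(1+\frac{q}{p}\Big)\geqslant\frac{1}{\alpha}+\frac{\alpha}{k}\geqslant 1+\frac{1}{k},
$$
because $1/\alpha+\alpha/k$ decreases on $(0,1]$.
\end{proof}

Let $C$ be a smooth projective curve. The following form of semipositivity is well known (cf.\ \cite{CP21}).

\begin{lemma}
\label{lemma:nef}
Let $f\colon Z\to C$ be a fibration with $Z$ normal, and let $\Theta$ be an effective $\mathbb{Q}$-divisor on $Z$. Suppose that $K_{Z/C}+\Theta$ is $\mathbb{Q}$-Cartier and $f$-ample, and that $(Z,\Theta)$ is log canonical over the generic point of $C$. Then $K_{Z/C}+\Theta$ is nef.
\end{lemma}

\begin{proof}
Take a log resolution $\mu\colon\tilde{Z}\to Z$. Let $\tilde{\Theta}$ be the positive horizontal part of $\mu^{*}(K_{Z}+\Theta)-K_{\tilde{Z}}$. Then $(\tilde{Z},\tilde{\Theta})$ is log canonical, and $\mu_{*}\tilde{\Theta}\leqslant\Theta$. For large and divisible $m$, we get an inclusion
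$$
(f\circ\mu)_{*}\mathcal{O}_{\tilde{Z}}\Big(m\big(K_{\tilde{Z}/C}+\tilde{\Theta}\big)\Big)\subseteq f_{*}\mathcal{O}_{Z}\Big(m\big(K_{Z/C}+\Theta\big)\Big)
$$
of vector bundles of the same rank. Direct images of relative pluricanonical sheaves of log canonical pairs are weakly positive (see Theorem~1.1 in \cite{Fu17}). So the first bundle is nef, and then the second one is nef too. Its pull back to $Z$ surjects onto $\mathcal{O}_{Z}(m(K_{Z/C}+\Theta))$.
\end{proof}

Let $S$ be a smooth del Pezzo surface of degree $k\leqslant 3$ over $\mathbb{C}(C)$, of any Picard rank. A \emph{model} of $S$ is a normal threefold $Z\to C$ with generic fibre $S$ such that $-K_{Z}$ is $\mathbb{Q}$-Cartier and relatively ample. We use three facts about K-stability (see \cite{OSS16}, \cite{Xu25}).

First, after a finite base change, $S$ has a model all of whose fibres are K-semistable. Second, such a model $Z$ satisfies
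\begin{equation}
\label{equation:CM}
K_{Z/C}^{3}=\deg\phi^{*}\Lambda,
\end{equation}
where $\phi\colon C\to\mathfrak{M}_{k}$ is the moduli map.

To state the third fact, let $A$ be an ample divisor on a surface $F$. An \emph{$m$-basis type divisor} is $\frac{1}{mN}\sum\mathrm{div}(s_{i})$, where $s_{1},\ldots,s_{N}$ is a basis of $H^{0}(F,mA)$. Let $\delta_{P}(A)$ be the limit, as $m\to\infty$, of the infima of the log canonical thresholds at $P$ of such divisors. If $F$ is K-semistable, then $F$ is klt and $\delta_{P}(-K_{F})\geqslant 1$ for all $P$ (see \cite{FO18}, \cite{BJ20}).

We also use the inequality of \cite{AZ23}: if $P$ is a smooth point of a normal surface $F$, and $\varepsilon_{P}(A)$ is the Seshadri constant, then
\begin{equation}
\label{equation:AZ}
\delta_{P}(A)\geqslant 3\varepsilon_{P}(A)/A^{2}.
\end{equation}

When all fibres are K-semistable, the next lemma is the known minimality of the CM degree (cf.\ \cite{BX19}, \cite{Ha22}). We need it for arbitrary fibres of smooth threefolds as well.

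\begin{lemma}
\label{lemma:minimal}
Let $Z$ be a model of $S$. Suppose that every fibre of $Z$ either is K-semistable, or is integral and lies in the smooth locus of $Z$. Then $K_{Z'/C}^{3}\geqslant K_{Z/C}^{3}$ for every model $Z'$ of $S$.
\end{lemma}

\begin{proof}
Let $m$ be large and divisible. Let $\mathcal{E}$ and $\mathcal{E}'$ be the direct images on $C$ of $\mathcal{O}_{Z}(-mK_{Z/C})$ and $\mathcal{O}_{Z'}(-mK_{Z'/C})$. They have the same rank $N=km^{2}/2+O(m)$, and they coincide outside a finite set that does not depend on $m$. By the Riemann--Roch theorem,
$$
\deg\mathcal{E}-\deg\mathcal{E}'=\frac{m^{3}}{6}\Big(K_{Z'/C}^{3}-K_{Z/C}^{3}\Big)+O\big(m^{2}\big).
$$

Fix a point $x$ of this finite set, with local parameter $u$, and let $F$ be the fibre of $Z$ over $x$. Choose a basis $s_{1},\ldots,s_{N}$ of $\mathcal{E}_{x}$ such that $u^{w_{1}}s_{1},\ldots,u^{w_{N}}s_{N}$ is a basis of $\mathcal{E}'_{x}$. The point $x$ contributes $\sum w_{i}$ to $\deg\mathcal{E}-\deg\mathcal{E}'$. In a neighbourhood of $F$, put
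$$
D_{m}=\frac{1}{mN}\sum_{i=1}^{N}\mathrm{div}\big(s_{i}\big).
$$
By Serre vanishing, $D_{m}|_{F}$ is an $m$-basis type divisor for $-K_{F}$.

Let $E$ be a component of the fibre of $Z'$ over $x$, and let $e$ be its multiplicity. The section $u^{w_{i}}s_{i}$ is regular on $Z'$, which gives
$$
ew_{i}+\mathrm{ord}_{E}\big(\mathrm{div}(s_{i})\big)\geqslant m\,a(E,Z).
$$
Hence $e\sum w_{i}\geqslant mN(a(E,Z)-\mathrm{ord}_{E}(D_{m}))$, and it is enough to prove that
\begin{equation}
\label{equation:canonical}
\limsup_{m\to\infty}\,\mathrm{ord}_{E}\big(D_{m}\big)\leqslant a(E,Z).
\end{equation}
If $E=F$, then both sides vanish. So we assume that $E$ is exceptional over $Z$, and we pick a closed point $P\in F$ of its centre.

Suppose that for every $c<1$, the pair $(F,cD_{m}|_{F})$ is klt at $P$ for $m\gg 0$. By inversion of adjunction, $(Z,F+cD_{m})$ is log canonical near $P$. Thus
$$
c\,\mathrm{ord}_{E}\big(D_{m}\big)\leqslant a(E,Z)+1-e\leqslant a(E,Z),
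$$
and \eqref{equation:canonical} follows. This settles the case of a K-semistable fibre.

Now let $F$ be integral, and let $Z$ be smooth along $F$. Then $F$ is a Gorenstein del Pezzo surface, possibly nonnormal. By \cite{HW81} and \cite{Re94}, it is a cubic in $\mathbb{P}^{3}$, a quartic in $\mathbb{P}(1,1,1,2)$, or a sextic in $\mathbb{P}(1,1,2,3)$. In particular, $|-lK_{F}|$ is base point free, where $l=2$ for $k=1$ and $l=1$ otherwise.

Suppose that $F$ is smooth at $P$. Let $A$ be the pull back of $-K_{F}$ to the normalization of $F$. Then $\varepsilon_{P}(A)\geqslant 1/l$, so \eqref{equation:AZ} gives $\delta_{P}(A)\geqslant 3/(lk)\geqslant 1$. The sections $s_{i}|_{F}$ extend to a basis of $H^{0}(mA)$, and $h^{0}(mA)/N\to 1$. Therefore the preceding argument applies.

Suppose that $F$ is singular at $P$. It is enough to show that $\mathrm{mult}_{P}(D_{m})\leqslant 1$ for $m\gg 0$, because then $(Z,D_{m})$ is canonical near $P$. A general curve in $|-lK_{F}|$ through $P$ has no component in $\mathrm{div}(s_{i})$. Intersecting them, we get
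$$
2\,\mathrm{mult}_{P}\big(\mathrm{div}(s_{i})\big)\leqslant mlk.
$$
This suffices for $k\leqslant 2$.

For $k=3$, the multiplicities are at most $3m/2$. For $j\leqslant m$, the space $H^{0}(F,-mK_{F})$ surjects onto $\mathcal{O}_{F,P}/\mathfrak{m}_{P}^{j}$, whose length is at least $j^{2}$. So at most $N-j^{2}$ of the sections $s_{i}$ have multiplicity at least $j$ at $P$. It follows that
$$
\mathrm{mult}_{P}\big(D_{m}\big)\leqslant\frac{1}{mN}\Bigg(\sum_{j=1}^{m}\big(N-j^{2}\big)+\frac{m}{2}\big(N-m^{2}\big)\Bigg).
$$
The right hand side tends to $17/18$.
\end{proof}

\section{Rigidity.}
\label{section:main}

The core of the proof is an inequality for threefolds. Let $C$ be a smooth projective curve with generic point $\eta$. Let $S$ be a smooth del Pezzo surface of degree $k$ over $\mathbb{C}(C)$, of any Picard rank.

\begin{lemma}
\label{lemma:key}
Let $f\colon W\to C$ be a smooth threefold with a birational morphism $\sigma\colon W_{\eta}\to S$. Let $\mathcal{M}$ be a base point free linear system on $W$, and let $t$ be a positive rational number. Suppose that
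$$
K_{W/C}+t\mathcal{M}\sim_{\mathbb{Q}}f^{*}D+E,
$$
where $E_{\eta}$ is effective and $\sigma$-exceptional, and every fibre of $f$ has a component whose coefficient in $E$ is nonpositive. Then $S$ has a model $X'$ with canonical singularities such that
$$
K_{X'/C}^{3}\leqslant k\big(k+3\big)\deg D.
$$
\end{lemma}

\begin{proof}
Add nonnegative multiples of fibres to $E$, and subtract them from $f^{*}D$. This does not increase $\deg D$. In this way we arrange that $E$ is effective and its support contains no whole fibre.

Let $\Theta$ be $t$ times the average of many general members of $\mathcal{M}$, so that $(W,\Theta)$ is klt. Let $(W_{1},\Theta_{1})$ be its minimal model over $C$. The image $E_{1}$ of $E$ is nef over $C$.

The map $W\dashrightarrow W_{1}$ contracts only components of $E$. So $\sigma$ descends to the generic fibre of $W_{1}$. On this surface $E_{1}$ is effective, nef and exceptional over $S$, hence zero. Thus $E_{1}$ is vertical and relatively nef, and its support still contains no whole fibre. Zariski's lemma gives $E_{1}=0$, so that $K_{W_{1}/C}+\Theta_{1}$ is $\mathbb{Q}$-linearly equivalent to the pull back of $D$.

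The image $\Theta_{S}$ of $\Theta$ on $S$ is equivalent to $-K_{S}$, and so it is ample. Let $G$ be the effective horizontal divisor on $W_{1}$ such that $(\Theta_{1}+G)_{\eta}$ is the pull back of $\Theta_{S}$. For small rational $\epsilon>0$, the pair
$$
\Big(W_{1},\ \Theta_{1}+\epsilon\big(\Theta_{1}+G\big)\Big)
$$
is klt and of log general type over $C$. Let $f'\colon X'\to C$ be its canonical model. Its generic fibre is $S$. The map $W\dashrightarrow X'$ extracts no divisors, and it contracts $E$ and $G$.

Let $\Theta'$ be the image of $\Theta$ on $X'$. Then $K_{X'}+(1+\epsilon)\Theta'$ is relatively ample, and
\begin{equation}
\label{equation:trivial}
K_{X'/C}+\Theta'\sim_{\mathbb{Q}}f'^{*}D.
\end{equation}
So $\Theta'$ and $-K_{X'}$ are $\mathbb{Q}$-Cartier and relatively ample, and $X'$ is a model of $S$.

Take a common resolution $\mu\colon\tilde{W}\to X'$ and $\nu\colon\tilde{W}\to W$. Then $\mu^{*}(K_{X'}+\Theta')=\nu^{*}(K_{W}+\Theta-E)$, which means that
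$$
K_{\tilde{W}}-\mu^{*}K_{X'}=\big(K_{\tilde{W}}-\nu^{*}K_{W}\big)+\nu^{*}E+\big(\mu^{*}\Theta'-\nu^{*}\Theta\big).
$$
The last term is effective by the negativity lemma, since $\Theta$ is nef. Hence $X'$ has canonical singularities.

Let $\mathcal{M}'$ be the image of $\mathcal{M}$ on $X'$, and let $F$ be a general fibre of $f'$. Neither $\mathcal{M}'$ nor $\mathcal{M}'|_{F}$ has fixed components. If $P$ is a base point of $\mathcal{M}'|_{F}$, then the corresponding fibre of $W$ dominates the blow up of $P$. The exceptional curve of this blow up has coefficient $1-t\,\mathrm{mult}_{P}(\mathcal{M}'|_{F})$ in $E$. So this number is nonnegative, and Lemma~\ref{lemma:lct} applies.

Thus, if $\Theta'$ is made up of sufficiently many general members of $\mathcal{M}'$, then $(X',(1+1/k)\Theta')$ is log canonical over $\eta$. Put $b=\deg D$. By \eqref{equation:trivial}, we have
$$
K_{X'/C}+\Big(1+\frac{1}{k}\Big)\Theta'\equiv\frac{1}{k}\Big(-K_{X'/C}+(k+1)bF\Big).
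$$
This divisor is relatively ample, so it is nef by Lemma~\ref{lemma:nef}.

For general $M_{1},M_{2}\in\mathcal{M}'$, the cycle $M_{1}\cdot M_{2}$ is effective, and $tM_{i}\equiv -K_{X'/C}+bF$. Therefore
$$
0\leqslant\Big(-K_{X'/C}+bF\Big)^{2}\cdot\Big(-K_{X'/C}+(k+1)bF\Big)=-K_{X'/C}^{3}+k\big(k+3\big)b,
$$
as required.
\end{proof}

We return to a del Pezzo fibration $\psi\colon X\to B$ with generic fibre $S$. From now on $\eta$ is the generic point of $B$. Suppose that $\psi$ is not rigid. Then there is a Mori fibre space $g\colon Y\to T$ and a birational map $X\dashrightarrow Y$ such that $\mathbb{C}(T)\ne\mathbb{C}(B)$.

The field $\mathbb{C}(B)$ is algebraically closed in $\mathbb{C}(X)$. If it were a proper subfield of $\mathbb{C}(T)$, then $S$ would be birational to a conic bundle, contrary to Theorem~\ref{theorem:surfaces}. So $\mathbb{C}(B)\not\subset\mathbb{C}(T)$. In other words, the map $Y\dashrightarrow B$ is not constant on a general fibre of $g$.

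We may replace $B$ by a smooth variety that maps birationally onto it, because this preserves the hypothesis of Theorem~\ref{theorem:main}. By the flattening theorem, after such a replacement there is a smooth variety $W$, with a birational morphism $p\colon W\to Y$ and a morphism $f\colon W\to B$ induced by $\psi$, such that
\begin{itemize}
\item[$(*)$] every divisor on $W$ whose image in $B$ has codimension at least $2$ is $p$-exceptional.
\end{itemize}

Choose a very ample divisor $H$ on $Y$ and a rational number $c>0$ such that
$$
K_{Y}+cH\equiv g^{*}A,
$$
where $A$ is an ample $\mathbb{Q}$-divisor on $T$. Put $\mathcal{M}=p^{*}|H|$. Let $t$ be the smallest number such that $K_{W}+t\mathcal{M}$ is pseudoeffective on the surface $W_{\eta}$. Then $t>0$. The next lemma is a version of the Noether--Fano inequality.

\begin{lemma}
\label{lemma:NF}
The inequality $t<c$ holds.
\end{lemma}

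\begin{proof}
Write $K_{W}=p^{*}K_{Y}+R$. Every $p$-exceptional divisor has positive coefficient in $R$, because $Y$ is terminal.

Let $G$ be the pull back to $W$ of a general hyperplane section of $B$. Then $p_{*}G$ dominates $T$. The variety $Y$ is $\mathbb{Q}$-factorial and $g$ is extremal, so $p_{*}G\equiv\alpha H+g^{*}N$ for some $\alpha>0$ and some $\mathbb{Q}$-Cartier divisor $N$. Write $G=p^{*}p_{*}G-R'$, where $R'$ is $p$-exceptional. Then
$$
K_{W}+c\mathcal{M}+\epsilon G\equiv p^{*}\Big(g^{*}\big(A+\epsilon N\big)+\epsilon\alpha H\Big)+\big(R-\epsilon R'\big),
$$
which is big for small $\epsilon>0$. Since $G$ is disjoint from $W_{\eta}$, the divisor $K_{W}+c\mathcal{M}$ is big on $W_{\eta}$.
\end{proof}

Now apply the minimal model program to the surface $W_{\eta}$ over $\mathbb{C}(B)$. Contract the extremal rays that are negative for $K+t\mathcal{M}$. They are $K$-negative, because $\mathcal{M}$ is nef. When $K+t\mathcal{M}$ has become nef, contract $K$-negative rays on which it vanishes. Such rays exist by the cone theorem, because $\mathcal{M}$ is nef and big and $K+t'\mathcal{M}$ is not nef for any $t'<t$.

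We end with a two-dimensional Mori fibre space on whose fibres $K+t\mathcal{M}$ is trivial. In particular, $t$ is rational. By Theorem~\ref{theorem:surfaces}, this Mori fibre space is isomorphic to $S$. So we obtain a birational morphism $\sigma\colon W_{\eta}\to S$ and an equivalence
\begin{equation}
\label{equation:adjoint}
K_{W/B}+t\mathcal{M}\sim_{\mathbb{Q}}f^{*}D+E,
\end{equation}
where $E_{\eta}$ is effective and $\sigma$-exceptional. We choose the $\mathbb{Q}$-divisor $D$ so that over the generic point of each prime divisor of $B$, the divisor $E$ is effective and its support does not contain the whole fibre. By $(*)$, the negative part of $E$ is $p$-exceptional.

Let $\Gamma$ be a general complete intersection curve in a general fibre of $g$. It misses any prescribed closed subset of codimension $2$ in $Y$. So we may regard it as a curve on $W$ that is disjoint from the $p$-exceptional divisors and is not contained in $\mathrm{Supp}(E)$. Lemma~\ref{lemma:NF} and \eqref{equation:adjoint} give
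\begin{equation}
\label{equation:negative}
f^{*}\big(K_{B}+D\big)\cdot\Gamma\leqslant\big(K_{W}+t\mathcal{M}\big)\cdot\Gamma=\big(t-c\big)H\cdot\Gamma<0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theorem:line}]
Here $B=\mathbb{P}^{1}$, and \eqref{equation:negative} means that $\deg D<2$. By Lemma~\ref{lemma:key}, the surface $S$ has a model $X'$ with canonical singularities such that
$$
K_{X'}^{3}=K_{X'/B}^{3}-6k<2k\big(k+3\big)-6k=2k^{2}.
$$

In the situation of (2), the threefold $X$ is a model of $S$ with irreducible fibres. The morphism $\psi$ has a section (see \cite{GHS03}), so the fibres along which $X$ is smooth are reduced. Lemma~\ref{lemma:minimal} gives $K_{X}^{3}\leqslant K_{X'}^{3}$.
\end{proof}

Now let $B$ have any dimension, and assume that $\phi$ is a morphism.

\begin{lemma}
\label{lemma:curve}
The inequality $f^{*}\phi^{*}\Lambda\cdot\Gamma\leqslant k(k+3)f^{*}D\cdot\Gamma$ holds.
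\end{lemma}

\begin{proof}
There is a closed subset $\Xi\subset B$ of codimension at least $2$ such that over its complement $f$ is flat and no fibre is contained in $\mathrm{Supp}(E)$. By $(*)$, the set $p(f^{-1}(\Xi))$ has codimension at least $2$. So we may assume that $f(\Gamma)\cap\Xi=\emptyset$.

There is also a dense open subset of $B$ over which $f$ is smooth, $E$ is horizontal, and $\sigma$ extends to a morphism onto a smooth family of del Pezzo surfaces that is birational and contracts $E$ on every fibre. We may assume that $f(\Gamma)$ meets this subset.

Choose a finite cover $C\to\Gamma$ such that the pull back of this family to $C$ has a model $Z$ with K-semistable fibres. Let $\gamma\colon C\to B$ be the induced morphism.

The scheme $W\times_{B}C$ is flat over $C$, its fibres are Gorenstein, and its generic fibre is smooth and irreducible. So it is an integral Gorenstein threefold, and its relative canonical class is the pull back of $K_{W/B}$. Let $V$ be its normalization, with projections $\nu\colon V\to W$ and $h\colon V\to C$. Then
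$$
K_{V/C}+t\nu^{*}\mathcal{M}\sim_{\mathbb{Q}}h^{*}\gamma^{*}D+\big(\nu^{*}E-Q\big),
$$
where the conductor $Q$ is effective and vertical.

Every fibre of $h$ has a component that is not contained in the support of $\nu^{*}E$. Its coefficient in $\nu^{*}E-Q$ is nonpositive. So Lemma~\ref{lemma:key} applies to a resolution of $V$ that does not change the generic fibre, and it produces a model $X'$ over $C$. Together with \eqref{equation:CM} and Lemma~\ref{lemma:minimal}, it gives
$$
\deg\gamma^{*}\phi^{*}\Lambda=K_{Z/C}^{3}\leqslant K_{X'/C}^{3}\leqslant k\big(k+3\big)\deg\gamma^{*}D.
$$
It remains to divide by the degree of $C\to\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
If $\psi$ is not rigid, then \eqref{equation:negative} and Lemma~\ref{lemma:curve} show that
$$
f^{*}\Big(k\big(k+3\big)K_{B}+\phi^{*}\Lambda\Big)\cdot\Gamma<0.
$$
The curves $\Gamma$ form a family that covers a dense subset of $W$. Hence the divisor $k(k+3)K_{B}+\phi^{*}\Lambda$ is not pseudoeffective.
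\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:cubic}]
By \cite{OSS16}, the space $\mathfrak{M}_{3}$ is the GIT quotient of the space of cubic surfaces. It has Picard rank $1$, and nodal cubics are stable. The discriminant descends to an effective $\mathbb{Q}$-Cartier $\mathbb{Q}$-divisor $\mathfrak{d}$ on $\mathfrak{M}_{3}$. A general pencil $Z\to\mathbb{P}^{1}$ of cubic surfaces has $32$ singular fibres and $K_{Z/\mathbb{P}^{1}}^{3}=8$. So $\mathfrak{d}\equiv 4\Lambda$ by \eqref{equation:CM}.

Let $\mu\colon B'\to B$ be a birational morphism from a smooth variety on which $\phi$ is a morphism. Let $\Delta'$ be the proper transform of $\Delta$. Then $\phi^{*}\mathfrak{d}\geqslant\Delta'$. The pair $(B,\frac{1}{72}\Delta)$ is canonical, because its boundary has multiplicity at most $1$ at every point. Hence
$$
4\big(18K_{B'}+\phi^{*}\Lambda\big)\equiv 72K_{B'}+\phi^{*}\mathfrak{d}\geqslant 72K_{B'}+\Delta'\geqslant\mu^{*}\big(72K_{B}+\Delta\big),
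$$
and Theorem~\ref{theorem:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:scroll}]
Put $d=d_{1}+d_{2}+d_{3}$. Then $K_{X}^{3}=6d+8n-18$. If $3d+4n\geqslant 18$, then $K_{X}^{3}\geqslant 18$, and rigidity follows from Theorem~\ref{theorem:line}.

Suppose that $3d+4n<18$. Then $n\leqslant 4$. We have $d_{1}\geqslant -n$ and $3d_{3}\geqslant -n$ (see \cite{BCZ04} or Section~2 of \cite{Ch08}), so $3d+4n\geqslant -n$. Thus $n>-18$. So $n$ is bounded, and then $d$ is bounded as well.
\end{proof}

\end{document}
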